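\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\GG}{\mathcal G}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ga}{\mathbb G_a}

\title{Cubic hypersurfaces as \'etale images of affine spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Cubic hypersurface, \'etale morphism, unirationality,
Keller map, additive torsor, Oka manifold}

\begin{document}

\begin{abstract}
We show that a smooth complex cubic hypersurface of dimension $n\ge3$
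receives an \'etale morphism from $\A^n$. This morphism can be chosen
surjective whenever $n\ge6$, and also for a family of smooth cubic
threefolds. For these cubics, Forstneri\v c's question on locally
biholomorphic surjections thus has a positive answer, given by an
algebraic map. It follows that a smooth projective \'etale image of an
affine space need not be rational.
\end{abstract}

\maketitle

\section{Introduction}

We work over $\CC$. A smooth variety $X$ of dimension $n$ is called an
\emph{\'etale image of $\A^n$} if there is a surjective \'etale morphism
$\A^n\to X$. Such a morphism is a unirational parametrization which
reaches every point of $X$ and has no critical points.

Forstneri\v c \cite[Theorem~1.6]{For} showed that a smooth complete
$n$-fold which is algebraically elliptic in the sense of Gromov admits
a morphism from $\A^n$ whose \'etale locus maps onto it. Kusakabe
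\cite[Theorem~1.2]{Kus} removed the completeness assumption at the
cost of one more variable. Both results apply to smooth cubic
hypersurfaces of dimension at least two, which are elliptic by a theorem
of Kaliman and Zaidenberg \cite{KZ}. Neither result gives control of
the critical locus. In the introduction of \cite{For}, Forstneri\v c
asks whether every Oka manifold of dimension $n$ is the image of a
locally biholomorphic map from $\CC^n$.

We consider the stronger, algebraic form of this question for cubic
hypersurfaces. Our first result removes the critical points.

\begin{theorem}\label{thm:dominant}
For every smooth cubic hypersurface $X\subset\PP^{n+1}$, $n\ge3$,
there is an \'etale morphism $\A^n\to X$.
\end{theorem}

The next two results add surjectivity.

\begin{theorem}\label{thm:main}
For $n\ge6$, every smooth cubic hypersurface in $\PP^{n+1}$ is an
\'etale image of $\A^n$.
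\end{theorem}

\begin{theorem}\label{thm:threefold}
Let $\Gamma\subset\PP^4$ be a rational normal quartic. The cubics which
have contact of order at least three with every tangent line of
$\Gamma$, at its point of tangency, form a linear system of
dimension~$12$. Its general member is smooth and is an \'etale image
of $\A^3$.
\end{theorem}

By the theorems of L\"uroth and Castelnuovo, an \'etale image of $\A^1$
or $\A^2$ is rational. Smooth cubic threefolds are irrational by
Clemens and Griffiths \cite{CG}, and very general ones are not stably
rational by Engel, de Gaay Fortman and Schreieder \cite{EFS}. So we
obtain the following.

\begin{corollary}
There are irrational smooth Fano threefolds of Picard rank one which are
\'etale images of $\A^3$. A very general cubic threefold receives an
\'etale morphism from $\A^3$ and is not stably rational.
\end{corollary}

We do not know whether surjectivity can be achieved for $n=4,5$, or for
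all smooth cubic threefolds.

The proofs rest on the classical third intersection construction, see
\cite{Kol02,KZ}. Let $p$ move along a rational curve $\Gamma$ on $X$.
A tangent line to $X$ at $p$ meets $X$ in a third point. This gives a
generically finite rational map from $\PP(T_X|_\Gamma)$ to $X$. It is
ramified along one divisor and contracts another. After deleting both,
we are left with a variety which has a finite \'etale cover fibered
over the punctured plane
\[
 \A^2_*=\A^2\setminus\{0\}.
\]
The passage from a complete rational curve to a finite quotient of
$\A^2_*$ is the device used by Dvorsky, Kaliman and Zaidenberg
\cite[Section~4]{DKZ} to lift sprays to cones. The fibers over $\A^2_*$
are affine quadrics, and isotropic directions of the second fundamental
form allow us to replace them by additive torsors. For affine lines on
related affine cubic surfaces, see Dubouloz and Kishimoto
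\cite[Section~3]{DK}.

It remains to cover an additive torsor over $\A^2_*$ by an affine
space. For this we adapt Alp\"oge's counterexample to the Jacobian
conjecture and Gallagher's versions of higher degree. We use their
description by tangent lines of a plane curve, which is due to Speyer;
see Gao \cite[Section~3]{Gao} for an account. The additional step here
is to make the plane curve a parabola, to high order, at one value of
the parameter, and then to modify the source over that value.

Section~\ref{sec:torsors} treats additive torsors.
Section~\ref{sec:tangent} describes the third intersection map and
contains the proof of Theorem~\ref{thm:dominant}.
Theorems~\ref{thm:main} and~\ref{thm:threefold} are proved in
Sections~\ref{sec:high} and~\ref{sec:three}, respectively.

\section{Additive torsors over the punctured plane}\label{sec:torsors}

We start with an explicit polynomial map.

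\begin{lemma}\label{lem:keller}
Let $m\ge1$ and $w=1+x+x^2y$. There are $a,b\in\CC[x,y,z]$ such that
\begin{enumerate}
\item[(a)] $dw\wedge db\wedge da=4\,dx\wedge dy\wedge dz$;
\item[(b)] $x^2b\equiv1$ and $xa\equiv1-4xy+2x^2z$ modulo $w^m$;
\item[(c)] the image of $(w,b,a):\A^3\to\A^3$ contains all points with
nonzero first coordinate.
\end{enumerate}
\end{lemma}

\begin{proof}
Put
\[
 \gamma=1+xy,\qquad u=1-2xy+x^2z,\qquad v=x\gamma=w-1,\qquad r=u\gamma,
\]
and
\[
 Q(t)=t^9(t-1)(10-9t),\qquad P(t)=(1-w^m)t^2+w^mQ(t).
\]
Then $Q(t)\equiv t-1$ modulo $(t-1)^3$. Denoting derivatives in $t$ by
a prime, define
\[
 \alpha=P'(r)-\gamma,\qquad \beta=P(r)-r\alpha.
\]
Since $t^2$ divides $P$, we have $\gamma\mid\alpha$ and
$\gamma^2\mid\beta$. Modulo $x^2$ we have $r\equiv1-xy$ and
$w^m\equiv1+mx$, so
\begin{align*}
 \alpha&\equiv-2mx+(1+mx)-(1+xy)=-x(m+y),\\
 \beta&=r(\gamma-r)+w^m\bigl(Q(r)-rQ'(r)+r^2\bigr)\equiv2xy-2xy=0.
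\end{align*}
Hence
\[
 a=\alpha/v\qquad\text{and}\qquad b=(\alpha^2+4\beta)/v^2
\]
are polynomials.

(a) Modulo $dv$ we have $d\beta=\gamma\,dr-r\,d\alpha$ and
$d\alpha=P''(r)\,dr-d\gamma$. Therefore
\[
 dw\wedge db\wedge da=4v^{-3}\gamma\,dv\wedge d\gamma\wedge dr.
\]
It remains to note that
$dv\wedge d\gamma\wedge dr=x^3\gamma^2\,dx\wedge dy\wedge dz$.

(b) Modulo $w^m$ the elements $x$ and $\gamma$ are units, and
$P(t)\equiv t^2$. So $\alpha\equiv\gamma(2u-1)$ and
$\alpha^2+4\beta\equiv\gamma^2$, which gives the two congruences.

(c) On the plane $x=0$ we have $w=1$, $dw=dx$ and $a=-m-y$. By (a),
$\partial b/\partial z=4$ there. Thus this plane maps onto the plane
$w=1$ of the target.

Now fix a point $(w,b,a)$ with $w\ne0,1$. It determines $v\ne0$,
$\alpha$ and $\beta$. It suffices to find a simple root $r$ of
\[
 f(t)=P(t)-\alpha t-\beta.
\]
Indeed, we then put $\gamma=f'(r)$, $x=v/\gamma$, $u=r/\gamma$, and
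solve for $y$ and $z$. Write $f=t^9g+h$ with $\deg g=2$ and
$\deg h\le2$. If $h=0$, then $1$ is a simple root. If $h\ne0$, then $f$
vanishes at $0$ to order at most $2$, and $f'h-fh'$ is $t^8$ times a
nonzero polynomial of degree at most $4$. A nonzero root of $f$ of
multiplicity $\mu\ge2$ is a root of the latter polynomial of
multiplicity at least $\mu-1\ge\mu/2$. So the nonzero multiple roots
have total multiplicity at most $8$. As $\deg f=11>2+8$, there is a
simple root.
\end{proof}

\begin{proposition}\label{prop:torsor}
Let $S$ be an affine space, possibly a point, and let $U$ be a
$\Ga^l$-torsor over $\A^2_*\times S$, where $l\ge1$. Then there is a
surjective \'etale $S$-morphism $\A^{l+2}\times S\to U$.
\end{proposition}

\begin{proof}
Suppose first that $l=1$. Let $(w,b)$ be the coordinates on $\A^2_*$.
The torsor is trivial over the affine sets $\{w\ne0\}$ and $\{b\ne0\}$.
The corresponding fiber coordinates $\zeta$ and $\zeta'$ satisfy
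\[
 w^m\zeta=\psi(w,b)+w^m\zeta',\qquad \psi\in\CC[S][w,b,b^{-1}],
\]
for some $m\ge1$. Take the polynomials $w,b,a$ of
Lemma~\ref{lem:keller} for this $m$. Since $x$ is a unit modulo $w^m$,
there is $Z\in\CC[S][x,y]$ with
\[
 1-4xy+2x^2Z\equiv x\,\psi(w,x^{-2})\pmod{w^m}.
\]
Substitute $z=Z+w^mz'$ in $a$ and $b$. By Lemma~\ref{lem:keller}(b),
$w$ and $b$ have no common zero, and $a-\psi(w,b)$ is divisible by
$w^m$ on $\{b\ne0\}$. So the formulas
\[
 \zeta=a/w^m,\qquad \zeta'=(a-\psi(w,b))/w^m
\]
define an $S$-morphism $\A^3_{x,y,z'}\times S\to U$.

The relative volume form
$dw\wedge db\wedge d\zeta=dw\wedge db\wedge d\zeta'$ pulls back to
$4\,dx\wedge dy\wedge dz'$. Hence our morphism is \'etale. It is
surjective over $\{w\ne0\}$ by Lemma~\ref{lem:keller}(c). Given
$b_0\ne0$ and $s\in S$, choose $x$ with $x^{-2}=b_0$, and then $y$ with
$w=0$. The $z'$-line over $(x,y,s)$ maps to the fiber of $U$ over
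$(0,b_0,s)$. This is a polynomial map $\A^1\to\A^1$ with nowhere
vanishing derivative, so it is onto.

For arbitrary $l$, apply the first case to $U_1=U/\Ga^{l-1}$. The
pullback of $U\to U_1$ to the affine variety $\A^3\times S$ is a trivial
$\Ga^{l-1}$-torsor. Its projection to $U$ is \'etale and surjective.
\end{proof}

We will also use the fact that vector bundles on $\A^2_*$ are trivial.
Indeed, such a bundle extends to a reflexive sheaf on $\A^2$, which is
locally free and hence free.

\section{Tangent lines along a rational curve}\label{sec:tangent}

Let $X=\{F=0\}\subset\PP(V)$ be a smooth cubic of dimension $n\ge3$,
and let $\Phi$ be the symmetric trilinear form with $\Phi(x,x,x)=F(x)$.
A rational curve $\Gamma:\PP^1\to X$ of degree $e\ge1$ is given by a
homogeneous map
\[
 p:\A^2_*\longrightarrow V\setminus\{0\},\qquad
 \xi=(\xi_0,\xi_1)\longmapsto p(\xi),
\]
of degree $e$ with $F(p)=0$. For $x\in V$ consider the binary forms
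\[
 A_x=\Phi(p,p,x),\qquad B_x=\Phi(p,x,x)
\]
of degrees $2e$ and $e$. A \emph{good root} for $[x]\in X$ is a simple
root of $A_x$ in $\PP^1$ which is not a root of $B_x$.

The spaces
\[
 T_\xi=\{v\in V:\Phi(p,p,v)=0\}/\CC p,\qquad p=p(\xi),
\]
form a vector bundle $T$ of rank $n$ on $\A^2_*$, the pullback of the
tangent bundle of $X$. It carries the second fundamental form
$q(v,v')=\Phi(p,v,v')$. By Euler's formula there is a section $\tau$ of
$T$, the velocity of $\Gamma$, such that
\[
 \partial p/\partial\xi_0\equiv-\xi_1\tau,\qquad
 \partial p/\partial\xi_1\equiv\xi_0\tau\pmod p.
\]
We call $\Gamma$ \emph{regular} if the linear form $q(\tau,\cdot)$ is
nonzero on every fiber of $T$, and \emph{asymptotic} if $q(\tau,\tau)$
vanishes identically. Set
\[
 U_\Gamma=\{v\in T:\ q(\tau,v)=q(v,v)=1\}.
\]
If $\tilde v\in V$ represents $v\in U_\Gamma$, then
$F(\tilde v+tp)=F(\tilde v)+3t$. So $v$ has a unique representative $x$
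with $F(x)=0$. The point $[x]$ is the third point of $X$ on the tangent
line at $[p]$ in the direction $v$.

\begin{lemma}\label{lem:third}
The morphism $U_\Gamma\to X$, $v\mapsto[x]$, is \'etale. Its image
consists of the points which have a good root.
\end{lemma}

\begin{proof}
Let $W\subset\PP^1\times X$ be the open part of the subscheme
$\{A_x(\xi)=0\}$ where $[\xi]$ is a good root for $[x]$. It is \'etale
over $X$. Its preimage $\widehat W$ in
$\A^2_*\times(V\setminus\{0\})$ is a $\Gm^2$-torsor over $W$. At a zero
$\xi$ of $A_x$, the vector $x$ defines an element of $T_\xi$, and
\begin{equation}\label{eq:derivative}
 dA_x=2q(\tau,x)\,(\xi_0\,d\xi_1-\xi_1\,d\xi_0),\qquad B_x=q(x,x).
\end{equation}
Thus $q(\tau,x)$ and $q(x,x)$ are units on $\widehat W$, and $U_\Gamma$
is the locus where both equal $1$. Their weights under $\Gm^2$ are
$(2e-2,1)$ and $(e,2)$. The determinant of these weights is $3e-4\ne0$.
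Hence $U_\Gamma\to W$ is a torsor under a finite group, and so it is
\'etale and surjective.
\end{proof}

\begin{proposition}\label{prop:asymptotic}
If $\Gamma$ is regular and asymptotic, then $U_\Gamma$ is an \'etale
image of $\A^n$.
\end{proposition}

\begin{proof}
When $q(\tau,v)=1$, we have $q(v+t\tau,v+t\tau)=q(v,v)+2t$. Therefore
\[
 U_\Gamma\simeq\{\bar v\in T/\OO\tau:\ q(\tau,\bar v)=1\}.
\]
This is a torsor under the vector bundle $\tau^\perp/\OO\tau$ on
$\A^2_*$, which is trivial of rank $n-2\ge1$.
Proposition~\ref{prop:torsor} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dominant}]
Since $X$ is covered by lines, it contains a free line $\Gamma=\PP(L)$,
see \cite[II.3.11]{Kol96}. A line is asymptotic. Its normal bundle
$N_\Gamma$ fits in the exact sequence
\[
 0\longrightarrow N_\Gamma(-1)\longrightarrow (V/L)\otimes\OO
 \xrightarrow{\ x\mapsto A_x\ }\OO(2)\longrightarrow0.
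\]
As $H^1(N_\Gamma(-1))=0$, every binary quadratic form equals $A_x$ for
some $x\in V$. By \eqref{eq:derivative}, $\Gamma$ is regular. Now use
Proposition~\ref{prop:asymptotic} and Lemma~\ref{lem:third}.
\end{proof}

\begin{remark}
This morphism misses the divisor where the quadratic form $A_x$ has a
double root. For surjectivity we need curves of higher degree.
\end{remark}

\section{Cubics of dimension at least six}\label{sec:high}

In this section $n\ge6$. A good root for $[x]$ is called
\emph{very good} if the linear forms $q(\tau,\cdot)$ and $q(x,\cdot)$
are independent at that root.

We use two standard facts about rational curves on the rationally
connected variety $X$. Any finite subset of $X$ lies on a very free
rational curve, and a tree of very free rational curves can be smoothed
to a very free rational curve; see \cite[IV.3.9 and II.7.6]{Kol96}.
For very free $\Gamma$ we have $H^1(\Gamma^*T_X(-2))=0$. So the map
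which assigns to a very free curve its $1$-jet at a given point of
$\PP^1$ is smooth.

\begin{lemma}\label{lem:curve}
There is a regular rational curve $\Gamma$ on $X$ such that
\begin{enumerate}
\item[(a)] every point of $X$ has at least $n+1$ very good roots;
\item[(b)] the restriction of $q$ to $\tau^\perp$ has rank at least $n-2$
everywhere, and rank $n-1$ at a general point.
\end{enumerate}
\end{lemma}

\begin{proof}
The Gauss map of $X$ is finite, and the kernel of its differential is
the kernel of $q$. Its restriction to any subvariety is generically an
immersion. Hence $q$ has corank at least $j$ only in codimension at
least $j$.

Fix $[x]\in X$ and let
\[
 D_x=\{[p]\in X:\ \Phi(p,p,x)=0,\ \Phi(p,x,x)\ne0\}.
\]
This set is nonempty. Indeed, in suitable coordinates
$x=(1,0,\ldots,0)$ and $F=y_0^2y_1+y_0Q+C$, where $Q$ and $C$ do not
involve $y_0$. Then $D_x$ is given by $y_1\ne0$, $2y_0y_1+Q=0$ and
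$Q^2=4y_1C$. If it were empty, then $Q^2-4y_1C$ would be a scalar
multiple of $y_1^4$. So $y_1$ would divide $Q$, $C$ and $F$, which is
impossible.

Thus $\dim D_x\ge n-1$, and we can choose $[p]\in D_x$ where $q$ has
corank at most one. A very free curve through $[p]$ with general
velocity has a very good root for $[x]$. Having a very good root on a
given curve is an open condition on $[x]$. So there are finitely many
very free curves $\Gamma_i$ such that every point of $X$ has a very good
root on one of them.

Take $n+2$ copies of each $\Gamma_i$ and mark one point on each copy,
so that all marked points have distinct images in $X$. Attach the
copies at the marked points to a very free curve passing through these
images. On the resulting tree, every point of $X$ has at least $n+1$
very good roots away from the nodes. Smooth the tree over a pointed
curve $(\Delta,0)$. The very good roots in the smooth loci of the fibers
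form a scheme which is \'etale over $\Delta\times X$. So the locus in
$\Delta\times X$ with at least $n+1$ such roots is open. It contains
$\{0\}\times X$, and $X$ is complete. Hence a general fiber satisfies
(a). The same argument shows that (a) is an open condition on $\Gamma$.

Finally, consider the following subsets of the total space of $T_X$:
the vectors in the kernel of $q$; all vectors at points where $q$ has
corank at least two; the isotropic vectors at points where $q$ has
corank one. Each has codimension at least two. After a general
deformation, the velocity of $\Gamma$ avoids all three. Moreover, at a
general point of $\Gamma$ the form $q$ is then nondegenerate and
$q(\tau,\tau)\ne0$. This gives regularity and (b).
\end{proof}

Fix such a curve $\Gamma$. It is not asymptotic, and the role played by
$\tau$ in Proposition~\ref{prop:asymptotic} is taken over by a field of
isotropic planes.

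\begin{lemma}\label{lem:planes}
There is an isotropic subbundle $N\subset\tau^\perp$ of rank two such that
\begin{enumerate}
\item[(a)] $N$ meets the radical of $q|_{\tau^\perp}$ trivially in
every fiber;
\item[(b)] every $[x]\in X$ has a good root at which $q(N,x)\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bundle $\tau^\perp$ descends to $\PP^1$. Let $\GG\to\PP^1$
parametrize the isotropic planes in its fibers which meet the radical
trivially. This morphism is smooth, since for such a plane $N$ the map
$\tau^\perp\to N^*$ is onto. It is surjective, since
$q|_{\tau^\perp}$ has rank at least $4$.

The generic fiber is the variety of isotropic planes of a nondegenerate
form of rank $n-1\ge5$ over $\CC(\PP^1)$. By Tsen's theorem, this form
has Witt index at least two. So the generic fiber is a homogeneous
projective variety with a rational point. It is therefore rational and
satisfies weak approximation. Outside a finite subset of $\PP^1$, the
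morphism $\GG\to\PP^1$ is proper. Approximating formal sections at the
points of this subset and at $n+1$ further points, we see that sections
of $\GG$ take arbitrary values at these $n+1$ points.

The space of sections has countably many components. So one of them
dominates the product of the $n+1$ fibers. For a general section
$\sigma$ in this component, generic smoothness shows that the global
sections of $E=\sigma^*T_{\GG/\PP^1}$ take arbitrary values at $n+1$
points. Thus all summands of $E$ have degree at least $n$, and
$H^1(E(-n-1))=0$. Let $H$ be an irreducible open set of sections with
this vanishing. Evaluation on $H$ at \emph{any} $n+1$ distinct points of
$\PP^1$ is smooth.

Let $s$ be a very good root for $[x]$. Then $q(x,\cdot)$ is nonzero on
$\tau^\perp$ at $s$. Write $\tau^\perp=R\oplus R_0$, where $R_0$ is the
radical. Each component of $\GG_s$ is stable under the connected group
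$\mathrm{SO}(R)\ltimes\operatorname{Hom}(R,R_0)$, so its planes span
$\tau^\perp$. Hence $q(N,x)=0$ defines a nowhere dense closed subset of
$\GG_s$.

By Lemma~\ref{lem:curve}(a), the sections in $H$ for which (b) fails at
a given point $[x]$ have codimension at least $n+1$. Since $\dim X=n$,
a general section in $H$ satisfies (b) at all points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose a basis $n_1,n_2$ of $N$ over $\A^2_*$ and put
$\nu_i=q(n_i,\cdot)$. Let $U^\circ\subset U_\Gamma$ be the open set where
$(\nu_1,\nu_2)\ne(0,0)$. By Lemmas~\ref{lem:third}
and~\ref{lem:planes}(b), the morphism $U^\circ\to X$ is \'etale and
surjective. We show that $U^\circ$ is an \'etale image of $\A^n$.

The forms $q(\tau,\cdot),\nu_1,\nu_2$ descend to $T/N$. They are
independent in every fiber by regularity and Lemma~\ref{lem:planes}(a).
Therefore
\[
 Y=\{\bar v\in T/N:\ q(\tau,\bar v)=1\}
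 \xrightarrow{\ (\xi,\nu_1,\nu_2)\ }\A^2_*\times\A^2
\]
is a $\Ga^{n-5}$-torsor. As $n-5\ge1$, Proposition~\ref{prop:torsor} with
$S=\A^2$ gives a surjective \'etale morphism $\A^{n-3}\times\A^2\to Y$
over $\A^2$. It restricts to a surjective \'etale morphism
\[
 \A^{n-3}\times\A^2_*\longrightarrow
 Y^\circ=\{(\nu_1,\nu_2)\ne(0,0)\}\subset Y.
\]
The fiber of $U^\circ\to Y^\circ$ over the class of $v$ consists of the
vectors $v+t_1n_1+t_2n_2$ with
\[
 q(v,v)+2t_1\nu_1(v)+2t_2\nu_2(v)=1.
\]
So $U^\circ\to Y^\circ$ is a $\Ga$-torsor, the action being translation
along $\nu_2n_1-\nu_1n_2$. Its pullback to $\A^{n-3}\times\A^2_*$ is
\'etale and surjective over $U^\circ$. By Proposition~\ref{prop:torsor}
with $S=\A^{n-3}$, this pullback is an \'etale image of $\A^n$.
\end{proof}

\section{Cubic threefolds with an asymptotic quartic}\label{sec:three}

Let $V^*$ be the space of polynomials in $t$ of degree at most $4$, and
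let $p(s)\in V$ be evaluation at $s$. This parametrizes the rational
normal quartic $\Gamma$. Polynomials in $s$ are regarded as binary
forms, so roots at infinity are counted. Cubic forms on $V$ correspond
bijectively to the symmetric polynomials
\[
 \phi(s,t,u)=\Phi(p(s),p(t),p(u))
\]
of degree at most $4$ in each variable.

Let $\NN$ be the space of cubic forms satisfying
$\Phi(p,p,p)=\Phi(p,p',p')=0$. It is $\mathrm{GL}_2$-invariant, and
$\PP(\NN)$ is the linear system of Theorem~\ref{thm:threefold}.
Differentiation shows that $F\in\NN$ if and only if $\Phi(p,p,\cdot)$
kills $p,p',p''$, that is,
\begin{equation}\label{eq:ab}
 \phi(s,s,t)=(t-s)^3\bigl(a(s)+b(s)t\bigr),\qquad \deg a,\deg b\le5.
\end{equation}
The space $\NN$ is cut out of a space of dimension $35$ by the vanishing
of $F(p)$, of degree $12$, and then of $q(\tau,\tau)$, of degree $8$.
So $\dim\NN\ge13$. If $a=b=0$, then $\phi$ is a scalar multiple of
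$(s-t)^2(s-u)^2(t-u)^2$. The corresponding cubic $J$ defines the secant
variety of $\Gamma$. It follows that $\dim\NN=13$ and that all pairs
$(a,b)$ occur.

Associate with $x\in V$ the binary quartic $\langle x,(t-s)^4\rangle$.
Up to constants, its partial derivatives are
$m_0=\langle x,(t-s)^3\rangle$ and $m_1=\langle x,t(t-s)^3\rangle$.
Let $g_x$ be their greatest common divisor. By \eqref{eq:ab},
$A_x=am_0+bm_1$. Hence, as $F$ runs over $\NN$, the form $A_x$ runs over
all octics divisible by $g_x$. The kernel
\[
 K_x=\{F\in\NN:A_x=0\}
\]
contains $J$ and has dimension $4+\deg g_x$.

The root multiplicities of the quartic and the value of $J$ divide
$\PP^4$ into six strata.
\[
\begin{array}{c|c|c|c|c}
 \text{stratum}&\text{multiplicities}&J(x)&\text{dimension}&\dim K_x\\
 \hline
 O_1&1,1,1,1&\ne0&4&4\\
 O_2&2,1,1&\ne0&3&5\\
 O_3&1,1,1,1&0&3&4\\
 O_4&2,2&\ne0&2&6\\
 O_5&3,1&0&2&6\\
 O_6&4&0&1&7
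\end{array}
\]
The strata $O_3$, $O_5$ and $O_6=\Gamma$ are the orbits of
$p(0)+p(\infty)$, $p'(0)$ and $p(0)$, respectively. We have
\begin{equation}\label{eq:values}
 F(x)=
 \begin{cases}
 3\bigl(A_x(0)+A_x(\infty)\bigr),& x=p(0)+p(\infty),\\
 A_x''(0),& x=p'(0).
 \end{cases}
\end{equation}
Here the value at $\infty$ is the leading coefficient. The second
formula follows from $F(p')+2\Phi(p,p',p'')=0$, which is the derivative
of $\Phi(p,p',p')=0$.

\begin{lemma}\label{lem:smooth}
A general $F\in\NN$ defines a smooth cubic on which $\Gamma$ is regular
and asymptotic.
\end{lemma}

\begin{proof}
By \eqref{eq:values}, and since $J\in\NN$, the base locus of $\NN$ is
$\Gamma$. Bertini's theorem gives smoothness away from $\Gamma$.
Smoothness and regularity at $p(0)$ hold if $\Phi(p,p,\cdot)$ and its
derivative are independent at $s=0$. These are the polynomials
\[
 t^3\bigl(a(0)+b(0)t\bigr),\qquad
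 -3t^2\bigl(a(0)+b(0)t\bigr)+t^3\bigl(a'(0)+b'(0)t\bigr).
\]
They are dependent only if $a(0)=0$ and $b(0)\bigl(a'(0)-3b(0)\bigr)=0$.
This has codimension two in $\NN$. By homogeneity of $\Gamma$, a general
$F$ avoids it at every point of $\Gamma$.
\end{proof}

\begin{lemma}\label{lem:pencil}
Let $[x]\in O_1\cup O_2$ and $K_x^0=\{F\in K_x:F(x)=0\}$. The linear map
$F\mapsto B_x$ has rank at least two on $K^0_x$.
\end{lemma}

\begin{proof}
Since $\dim K_x^0\ge3$, it suffices to show that the kernel has
dimension at most one. As $J(x)\ne0$, projection from $[x]$ embeds
$\Gamma$ as a smooth rational quartic $\bar\Gamma\subset\PP^3$. It lies
on a unique quadric $\Sigma=\{Q=0\}$, which is smooth, and one ruling of
$\Sigma$ cuts a pencil of degree three on $\bar\Gamma$. This pencil is
totally ramified at $s$ exactly when $x$ lies in the osculating plane of
$\Gamma$ at $s$, that is, when $m_0(s)=m_1(s)=0$. There is at most one
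such point. By the Hurwitz formula there are thus at least two simple
ramification points, and they lie on distinct lines $L_1,L_2$ of the
ruling. At each of them the osculating plane of $\bar\Gamma$ is the
tangent plane of $\Sigma$. At a general point of $\bar\Gamma$ these two
planes differ.

Let $F\in\NN$ satisfy $A_x=B_x=0$. Then $F$ is singular at $[x]$ and
vanishes on the cone over $\bar\Gamma$. Fixing a linear form $\ell$ with
$\ell(x)=1$, we can write
\[
 F=\lambda\ell Q+C,
\]
where $\lambda\in\CC$ and $C$ is a cubic form on $\PP^3$ vanishing on
$\bar\Gamma$. Along $\Gamma$ the covector $dF=\lambda\ell\,dQ+dC$ kills
the osculating planes. So $C|_\Sigma$ is singular at the two
ramification points. If $C|_\Sigma\ne0$, its divisor is $\bar\Gamma$ plus
two lines of the ruling, and these must be $L_1$ and $L_2$. Thus
$C|_\Sigma$ lies in a fixed space of dimension one.

If $C|_\Sigma=0$, then $F=\ell'Q$ for a linear form $\ell'$, and
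$\ell'\,dQ$ kills the osculating planes. This forces $\ell'=0$ on
$\Gamma$, and so $F=0$.
\end{proof}

\begin{lemma}\label{lem:count}
For general $F\in\NN$, every point of $\{F=0\}$ has a good root.
\end{lemma}

\begin{proof}
For $[x]\in\PP^4$, let $Z_x$ be the set of $F\in\NN$ such that $F(x)=0$,
$B_x\ne0$, and $[x]$ has no good root. Since $\Gamma$ spans $\PP^4$, the
condition $B_x\ne0$ holds at all smooth points of the cubic. In view of
Lemma~\ref{lem:smooth}, it is enough to prove that
\begin{equation}\label{eq:bound}
 \dim Z_x\le12-\dim O_i\qquad\text{for }[x]\in O_i.
\end{equation}
Let $F\in Z_x$, let $\Xi$ be the set of simple roots of $A_x$, and put
$j=|\Xi|$. The quartic $B_x$ vanishes on $\Xi$, so $j\le4$. The octics
with exactly $j$ simple roots form a set of dimension
\begin{equation}\label{eq:dims}
 1+j+\lfloor(8-j)/2\rfloor=5,\,5,\,6,\,6,\,7
 \qquad\text{for }j=0,\,1,\,2,\,3,\,4.
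\end{equation}
We bound $\dim Z_x$ by means of the map $F\mapsto A_x$.

\emph{The strata $O_1$ and $O_2$.} Each fiber lies in a coset of
$K_x^0$. By Lemma~\ref{lem:pencil}, for $j=2,3$ the vanishing of $B_x$
on $\Xi$ imposes at least one condition on this coset, except for
finitely many $\Xi$. For $j=4$ it imposes at least two conditions,
except for a family of sets $\Xi$ of dimension at most one. The octics
with exceptional $\Xi$ form a set of dimension at most $4$. Now
\eqref{eq:dims} gives $\dim Z_x\le5+\dim K_x^0$ in all cases. This is
$8$ on $O_1$ and $9$ on $O_2$.

\emph{The stratum $O_3$.} Take $x=p(0)+p(\infty)$. By
\eqref{eq:values}, $A_x$ lies in a fixed hyperplane. The nonzero octics
with given root multiplicities form an irreducible
$\mathrm{GL}_2$-invariant set, which lies in no hyperplane. So the
dimensions in \eqref{eq:dims} drop by one. The fibers have dimension at
most $4$. For the cubic $J\in K_x$, the form $B_x$ is a nonzero multiple
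of $\xi_0^2\xi_1^2$. Hence for $j=4$ the fibers have dimension at most
$3$. Thus $\dim Z_x\le9$.

\emph{The stratum $O_4$.} A nonzero $A_x$ has at most six distinct
roots, and two of them are fixed. Such octics form a set of dimension at
most $5$. As $J(x)\ne0$, the fibers have dimension at most $5$. Thus
$\dim Z_x\le10$.

\emph{The stratum $O_5$.} Take $x=p'(0)$. By \eqref{eq:values}, $s^3$
divides $A_x$. The possible octics form a set of dimension at most $4$
for $j\le2$, and at most $5$ for $j=3,4$. The fibers have dimension at
most $6$. For the cubic $J$, the form $B_x$ is a nonzero multiple of
$s^4$. Hence for $j\ge1$ the fibers have dimension at most $5$. Thus
$\dim Z_x\le10$.

\emph{The stratum $O_6$.} Take $x=p(0)$. Then $A_x=-s^3a(s)$ and
$B_x=s^3(a(0)+b(0)s)$, so $j\le1$. The possible octics form a set of
dimension at most $4$, and the fibers have dimension at most $7$. Thus
$\dim Z_x\le11$.

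This proves \eqref{eq:bound}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threefold}]
We have seen that $\dim\PP(\NN)=12$. Let $X$ be a general member. By
Lemma~\ref{lem:smooth} and Proposition~\ref{prop:asymptotic}, $X$ is
smooth and $U_\Gamma$ is an \'etale image of $\A^3$. By
Lemmas~\ref{lem:third} and~\ref{lem:count}, the morphism
$U_\Gamma\to X$ is \'etale and surjective.
\end{proof}

\end{document}
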